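\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}
\newtheorem{question}[dummy]{Question}
\newtheorem{construction}[dummy]{Construction}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Perf}{\mathrm{Perf}}

\begin{document}

\title[Contact push-offs of Legendrian surfaces]{Inverted Reeb chords and contact push-offs of Legendrian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many contact embeddings of the unit cotangent bundle of $S^2$ into the standard contact $5$-sphere that are formally isotopic but pairwise not contact isotopic. This settles a conjecture of Casals and Etnyre in the one dimension left open by Zhou. The embeddings are push-offs of Legendrian spheres obtained by inverting a row of contractible Reeb chords, an operation modeled on the Lagrangian surgery term in the skein relation of Rutherford and Sullivan. They are distinguished by a torsion class in the symplectic cohomology of the fillings of their branched double covers.
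\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Contact submanifolds of codimension $2$ are the higher dimensional counterparts of transverse knots. Their classical invariants are recorded by the {\it formal isotopy class}, which retains only the underlying smooth embedding and the homotopical information in its derivative. A basic problem is to determine how many contact isotopy classes a single formal class can contain. In this article we show that in the standard contact $S^5$ there can be infinitely many.

The submanifolds that we use come from Legendrians. A Legendrian sphere $\Lambda \subset S^{2n+1}$ has a neighborhood modeled on $J^1\Lambda = T^*\Lambda \times \R$. A small disk bundle in $T^*\Lambda \times \{0\}$ is called the {\it ribbon} of $\Lambda$, and its boundary $B(\Lambda)$ is the {\it contact push-off}. This is a contact submanifold isomorphic to the unit cotangent bundle $S^*S^n$. For $n=2$ it is $\R P^3$ with its standard contact structure.

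Casals and Etnyre \cite{CE} proved for all $n \geq 2$ that the push-offs of the Legendrian unknot and of a loose unknot are formally isotopic but not contact isotopic. They conjectured that there are infinitely many contact embeddings $S^*S^n \rightarrow S^{2n+1}$ that are formally isotopic and pairwise not contact isotopic. Further non-isotopic embeddings were found by C\^ot\'e and Fauteux-Chapleau \cite{CF} and by Avdek \cite{Av2}, and Zhou \cite{Z2} proved the conjecture in all dimensions $2n+1 \geq 7$. To our knowledge, the case of $S^5$ has remained open.

\medskip

\noindent{\bf Conventions.} Contact structures are co-oriented, and contactomorphisms preserve co-orientations. The sphere $S^5$ always carries its standard contact structure. Coefficients are in $\Z$ unless indicated.

\begin{theorem} \label{thm:main}
There are Legendrian spheres $\Lambda_p \subset S^5$, one for each prime $p$, with the following properties.
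\begin{enumerate}
\item Each $B(\Lambda_p)$ is formally isotopic to the push-off of the Legendrian unknot.
\item If $p \neq q$, then no contactomorphism of $S^5$ carries $B(\Lambda_p)$ to $B(\Lambda_q)$.
\end{enumerate}
In particular, the conjecture of Casals and Etnyre holds in dimension $5$.
\end{theorem}

As in \cite{CE, Z2}, the submanifolds are distinguished by their branched double covers. For a Liouville domain $W$ with $c_1(W)=0$, we write
\[
\acc: H^*(W) \rightarrow SH^*(W)
\]
for the acceleration map to symplectic cohomology.

\begin{theorem} \label{thm:fillings}
The spheres $\Lambda_p$ can be chosen so that the double cover $Y_p$ of $S^5$ branched along $B(\Lambda_p)$ satisfies:
\begin{enumerate}
\item[(F1)] There is a Weinstein filling $W_p$ of $Y_p$ that is homotopy equivalent to $S^3$, and restriction is an isomorphism $H^3(W_p) \cong H^3(Y_p) \cong \Z$.
\item[(F2)] For every Liouville filling $W$ of $Y_p$ with $H^2(W)=0$, there is a class $u \in H^3(W)$ such that $\acc(u)=0$ and $u|_{Y_p}$ is $p$ times a generator.
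\item[(F3)] The map $\acc: H^3(W_p;\F_p) \rightarrow SH^3(W_p;\F_p)$ is injective.
\end{enumerate}
\end{theorem}

Taken together, these statements say that the generator of $H^3(W_p)$ has order exactly $p$ in $SH^3(W_p)$, and that the upper bound on the order is forced by the contact boundary.

The difficulty particular to dimension $5$ lies in (F2). Symplectic cohomology is an invariant of a filling, and to obtain from it an invariant of the boundary one usually asks that the boundary be {\it asymptotically dynamically convex} (abbrv. ADC) in the sense of Lazarev \cite{L1}. For surgery on a Legendrian $2$-sphere, the standard criterion requires every Reeb chord to have positive degree. However, duality \cite{EESa} pairs degree $k$ with degree $1-k$. Consequently, the dg-algebra of such a sphere over a field is either acyclic or has the linearized homology of the unknot. Our argument does not require $Y_p$ to be ADC. We show instead that $Y_p$ is the negative end of a Weinstein cobordism whose positive end is ADC, and that enough information passes down this cobordism.

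\subsection{Contact structures on $S^2 \times S^3$}

Infinite families of contact structures on $S^2\times S^3$ are well known. The branched covers provide a family whose fillings all have the topology of a cotangent bundle; see \cite{L1} for such families in higher dimensions. We call a cobordism a {\it homology product} if the inclusion of each end induces an isomorphism on homology.

\begin{theorem} \label{thm:cobordism}
Each $W_p$ is almost symplectomorphic to the disk cotangent bundle of $S^3$. If $p \neq q$, then no Liouville cobordism from $Y_p$ to $Y_q$ is a homology product. In particular, the $Y_p$ are pairwise not contactomorphic.
\end{theorem}

\subsection{Further questions}

Our invariant lies in $H^3$ of the branched cover, so it gives no information about smoothly unknotted spheres.

\begin{question}
Does the formal class of the standard embedding $S^3 \subset S^5$ contain infinitely many contact isotopy classes?
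\end{question}

Theorem \ref{thm:fillings} shows that the push-off retains some of the Floer theory of a Legendrian surface. We do not know how much.

\begin{question}
Are the augmentation numbers of a Legendrian surface $\Lambda \subset \R^5$, as defined in \cite{RS}, determined by the contact isotopy class of $B(\Lambda)$?
\end{question}

\subsection{Methods and organization}

Our starting point is the mechanism behind the skein relation of Rutherford and Sullivan. In comparing the resolutions of a double point of a Legendrian surface, they find that removing a contractible Reeb chord of degree $0$ by Lagrangian surgery corresponds to requiring that the chord have an invertible value \cite[Section 5.3]{RS}. We use this idea in two ways.
\begin{itemize}
\item[(i)] In addition to a single chord, we invert a whole row of $p+1$ chords. A row of this length cannot be invertible over a field, but it is invertible over a Leavitt algebra, and that algebra has a trace in characteristic $p$. This leads to (F3).
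\item[(ii)] The inversion can be undone by attaching Weinstein handles. Doing so returns us to a link of clasped Legendrian spheres for which every cyclic word of Reeb chords has positive degree. This leads to (F2).
\end{itemize}
The formulas of \cite{RS} treat one chord at a time with values in a field, so we do not invoke them directly. We carry out the inversion by deleting Lagrangian disks, and we compute its effect with the results of Ganatra, Pardon, and Shende \cite{GPS2, GPS3}.

Several other ingredients are also borrowed. Deleting Lagrangian disks and then repairing the topology with flexible handles is the method of Lazarev and Sylvan \cite{LS}, which builds on \cite{AS}. Lazarev \cite{L2} studied the relations that handles impose on the classes of cocores, as well as their images under $\acc$. Legendrians whose algebras behave like Leavitt algebras appear in \cite{Si, DRG}. The independence of fillings that we use for ADC manifolds is a theorem of Zhou \cite{Z1}.

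\medskip

Section \ref{sec:Leavitt} contains the algebra that we need, and Section \ref{sec:background} states the results quoted from the literature. The spheres $\Lambda_p$ are constructed in Section \ref{sec:construction}, where we also verify (F1). Sections \ref{sec:F2} and \ref{sec:F3} prove (F2) and (F3), and can be read in either order. Theorems \ref{thm:main} and \ref{thm:cobordism} are deduced in Section \ref{sec:conclusion}.

\section{Leavitt algebras and traces} \label{sec:Leavitt}

From here through Section \ref{sec:F3}, we fix a prime $p$.

\begin{definition}[\cite{Le}]
The {\bf Leavitt algebra} $L$ is the unital $\F_p$-algebra with generators $s_1, \ldots, s_{p+1}, t_1, \ldots, t_{p+1}$ and relations
\[
t_is_j = \delta_{i,j}, \quad \quad s_1t_1 + \cdots + s_{p+1}t_{p+1} = 1.
\]
\end{definition}

The relations say that the row $(s_1 \, \cdots \, s_{p+1})$ defines an isomorphism of right modules $L^{p+1} \rightarrow L$. Since an infinite dimensional vector space is isomorphic to the sum of $p+1$ copies of itself, $L$ has a non-zero representation, and so $L \neq 0$.

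\begin{proposition}[cf. \cite{AF}] \label{prop:trace}
There is a linear map $\tr: L \rightarrow \F_p$ with $\tr(1)=1$ and $\tr(xy) = \tr(yx)$ for all $x,y \in L$.
\end{proposition}

\begin{proof}
Give each $s_i$ weight $1$ and each $t_i$ weight $-1$; the relations are homogeneous. For a word $u = i_1 \cdots i_n$, put $s_u = s_{i_1} \cdots s_{i_n}$ and $t_u = t_{i_n} \cdots t_{i_1}$. The products $s_ut_v$ span $L$.

The $s_ut_v$ with $u$ and $v$ both of length $n$ form a system of matrix units, so they span a full matrix algebra $L_n \subset L$. The identity $s_ut_v = \sum_i s_{ui}t_{vi}$ shows that $L_n \subset L_{n+1}$, and that the matrix trace of $L_{n+1}$ restricts to $p+1$ times that of $L_n$. Because $p+1=1$ in $\F_p$, these traces define a linear map on the weight $0$ part of $L$, with $\tr(s_ut_v) = \delta_{u,v}$. Extend it by $0$ on the other weights.

The elements $x$ satisfying $\tr(xy)=\tr(yx)$ for all $y$ form a subalgebra, so it is enough to treat the generators. For $x=s_i$ we may take $y = s_ut_{jv}$ with $u$ and $v$ of equal length. Then $xy = s_{iu}t_{jv}$ and $yx = \delta_{i,j}s_ut_v$, and both have trace $\delta_{i,j}\delta_{u,v}$. The case $x=t_i$ follows by applying the anti-automorphism that exchanges each $s_i$ with $t_i$.
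\end{proof}

The weights play no further role. When $L$ is viewed as a dg-algebra, it is placed entirely in degree $0$.

\section{Weinstein domains and their boundaries} \label{sec:background}

Unless stated otherwise, Weinstein domains have dimension $6$ and are considered up to Weinstein homotopy.

\subsection{Cotangent bundles and doubles}

For a compact $3$-manifold $Q$, we write $D^*Q$ for its disk cotangent bundle with corners rounded. We take the Liouville field to point outward along $\partial Q$, so that a handle decomposition of $Q$ determines a Weinstein handle decomposition of $D^*Q$. The contact manifold $\partial D^*Q$ contains $\partial Q$ as a Legendrian surface, and it contains the cosphere bundle of $Q$ away from a collar of $\partial Q$. If a $2$-handle of $Q$ has cocore arc $\gamma$, then the corresponding Weinstein $2$-handle has belt sphere $\partial(D^*Q|_\gamma)$.

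Given a Weinstein domain $Z$, a compact $3$-manifold $R$, and a Legendrian embedding of $\partial R$ into $\partial Z$, one can attach $D^*R$ to $Z$ as a generalized handle with core $R$; see \cite{EGL}. For $R=D^3$ this is the Weinstein $3$-handle along a Legendrian sphere $K$, and we denote it by $H_K$. If $Z=D^*Q$ and $\partial R$ is identified with a union of components of $\partial Q$, then the result is $D^*(Q \cup R)$.

\begin{definition}
Let $\Lambda \subset \partial Z$ be a Legendrian sphere. The {\bf double} $\mathcal{D}(Z,\Lambda)$ is obtained from two copies of $Z$ by attaching $D^*(\Lambda \times [-1,1])$ along the two copies of $\Lambda$.
\end{definition}

\begin{proposition}[\cite{CE, Av1}] \label{prop:cover}
Let $\Lambda \subset S^5$ be a Legendrian sphere.
\begin{enumerate}
\item The formal isotopy class of $B(\Lambda)$ depends only on the formal Legendrian isotopy class of $\Lambda$.
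\item The double cover of $S^5$ branched along $B(\Lambda)$ has a contact structure that is determined up to contactomorphism by the pair $(S^5, B(\Lambda))$. If $Z$ is a Weinstein filling of $S^5$, then this cover is $\partial \mathcal{D}(Z,\Lambda)$.
\end{enumerate}
\end{proposition}

In (2), the covering involution exchanges the two copies of $Z$ and acts by $-1$ on the second factor of $T^*\Lambda \times T^*[-1,1]$.

\subsection{Loose Legendrians and ambient surgery}

A Weinstein domain is {\bf flexible} if it can be built by attaching handles in succession so that each $3$-handle is attached along a loose sphere.

\begin{proposition} \label{prop:flex}
The following statements hold.
\begin{enumerate}
\item Any two Legendrian $2$-spheres in $S^5$ are formally Legendrian isotopic \cite[Appendix A]{Mu}.
\item A Legendrian sphere that meets the belt sphere of a Weinstein $2$-handle transversally in a single point is loose \cite[Section 2]{CM}.
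\item A flexible Weinstein structure on the $6$-ball is homotopic to the standard one \cite[Chapter 14]{CiE}.
\end{enumerate}
\end{proposition}

Given a Legendrian surface $K_-$ and a framed isotropic arc with endpoints on $K_-$, {\bf ambient $0$-surgery} produces a Legendrian surface $K_+$ by adding a thin tube along the arc.

\begin{proposition}[\cite{DR}] \label{prop:surgery}
Ambient $0$-surgery has the following properties.
\begin{enumerate}
\item The Legendrian isotopy class of $K_+$ is unchanged by isotopies of $K_-$ together with the framed arc, and by thinning the tube.
\item There is an exact Lagrangian cobordism from $K_-$ to $K_+$ consisting of a single $1$-handle, with a primitive that vanishes on the negative end. It is cylindrical away from the arc.
\item In $\R^5$, if the arc is generic and the tube is thin, then the Reeb chords of $K_+$ are those of $K_-$ together with one chord of degree $1$ on the tube.
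\end{enumerate}
\end{proposition}

Adding a half-turn to the framing changes by one the jump of a Maslov potential across the tube. Therefore, if the arc joins two different components of a graded Legendrian, the framing can be chosen so that the grading extends over $K_+$ and over the cobordism.

\subsection{Symplectic cohomology and dynamical convexity}

The acceleration map belongs to an exact sequence
\begin{equation} \label{eq:LES}
SH^{2}_+(W) \stackrel{\delta}{\longrightarrow} H^3(W) \stackrel{\acc}{\longrightarrow} SH^3(W),
\end{equation}
and it commutes with change of coefficients. An exact embedding of Liouville domains $V \subset W$ induces a transfer map $SH^*(W) \rightarrow SH^*(V)$ that carries $\acc(u)$ to $\acc(u|_V)$; see \cite{Vi}.

\begin{definition}[\cite{L1}]
A closed contact $5$-manifold with $c_1=0$ is {\bf ADC} if there are contact forms $\alpha_1 \geq \alpha_2 \geq \cdots$ and numbers $T_i \rightarrow \infty$ such that every contractible Reeb orbit of $\alpha_i$ with action less than $T_i$ is non-degenerate and has positive Conley-Zehnder index.
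\end{definition}

A Liouville filling $W$ of $Y$ is {\bf topologically simple} if $c_1(W)=0$ and $\pi_1(Y) \rightarrow \pi_1(W)$ is injective.

\begin{theorem}[{\cite[Theorem A]{Z1}}] \label{thm:Zhou}
If $Y$ is ADC, then the composition $SH^*_+(W) \rightarrow H^{*+1}(W) \rightarrow H^{*+1}(Y)$ has the same image for all topologically simple Liouville fillings $W$ of $Y$.
\end{theorem}

\begin{proposition}[\cite{BEE, L1}] \label{prop:orbits}
Let $Y$ be a closed contact $5$-manifold with $c_1=0$.
\begin{enumerate}
\item Fix a non-degenerate contact form, a generic graded link of Legendrian spheres, and $T>0$. After sufficiently thin handles are attached along the link, the Reeb orbits of action less than $T$ are non-degenerate. Each is either an orbit of $Y$ or corresponds to a cyclically composable word of Reeb chords of the link. In the second case, its Conley-Zehnder index is the sum of the degrees of the chords.
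\item If $Y$ is ADC, then so is the result of surgery on a loose Legendrian sphere in $Y$.
\end{enumerate}
\end{proposition}

\subsection{Wrapped Fukaya categories}

We write $\W(W)$ for the split closed triangulated envelope of the wrapped Fukaya category of $W$, and $\W(W,\mathcal{K})$ for the version stopped at a Legendrian $\mathcal{K}$. Gradings come from a trivialization of the canonical bundle, and the background class is trivial.

\begin{proposition} \label{prop:OC}
Let $C$ be the cocore of a $3$-handle of a Weinstein domain $W$, and let $[C] \in H^3(W)$ be its Poincar\'e dual.
\begin{enumerate}
\item The open-closed map $HH_0(\W(W)) \rightarrow SH^3(W)$ sends the class of $\mathrm{id}_C$ to $\pm\acc([C])$ \cite{GPS1, L2}.
\item Over a field, the open-closed map is an isomorphism \cite{CDGG}.
\item If the handle is attached last, along a loose sphere, then $HW^*(C,C)=0$ \cite{BEE, EL, Mu}. Hence $\acc([C])=0$.
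\end{enumerate}
\end{proposition}

We use (3) over $\Z$. [It is enough to know the vanishing of $HW^*(C,C)$ over fields, since a complex of free abelian groups that is acyclic over every prime field is acyclic.]

\begin{proposition}[\cite{GPS2, GPS3}] \label{prop:GPS}
Work over a field.
\begin{enumerate}
\item Let $M$ be a compact, spin, real analytic manifold with boundary, and let $\mathcal{K}$ be a closed analytic Legendrian in the cosphere bundle of $\mathrm{int}\, M$. Then $\W(D^*M, \partial M \cup \mathcal{K})$ is opposite to the category of compact objects among complexes of sheaves on $\mathrm{int}\, M$ with singular support at infinity in $\mathcal{K}$. Cotangent fibers corepresent stalks, and linking disks of $\mathcal{K}$ corepresent microstalks. These objects generate.
\item The category $\W(D^*M,\mathcal{K})$ is the split closed quotient of $\W(D^*M, \partial M \cup \mathcal{K})$ by the cotangent fibers at points near $\partial M$.
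\item Let $V$ be obtained from a Weinstein domain $Z$ by attaching $D^*R$ along $\mathcal{K} = \partial R$. Then $\W(V)$ is the split closed homotopy pushout of
\[
\W(Z,\mathcal{K}) \longleftarrow \W(T^*\mathcal{K}) \longrightarrow \W(D^*R,\partial R),
\]
where both functors send cotangent fibers of $\mathcal{K}$ to linking disks.
\end{enumerate}
\end{proposition}

When $\mathcal{K}$ is empty and $M$ is connected, (1) identifies $\W(D^*M,\partial M)$ with the perfect modules over the algebra $C_{-*}(\Omega M)$ of chains on the based loop space.

\section{Construction of the Legendrian spheres} \label{sec:construction}

We start from the unknot in the boundary of the standard ball $D^*D^3$. We alter the ball away from the unknot, and then check that the altered domain is again the standard ball.

\subsection{The spheres $K$ and $E$}

Let $D \subset \R^3$ be the closed ball of radius $10$ about the origin, and put
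\[
z_0 = (-5,0,0), \quad z_1 = (0,0,0), \quad z_2 = (5,0,0).
\]
Let $Q$ be $D$ with the open balls of radius $1/2$ about $z_0$ and $z_1$ removed. Its boundary consists of the outer sphere $\Lambda$ and two inner spheres $A_0$ and $A_1$. The classes $e_j = [A_j]$ form a basis of $H_2(Q)$, with $[\Lambda] = e_0+e_1$. Since $Q$ is built from a $0$-handle and two $2$-handles, the domain $D^*Q$ has no $3$-handles.

\begin{construction} \label{cons:K} ({\it The sphere $K$})
Choose $2p$ distinct points $x_0, \ldots, x_{2p-1}$ so that
\begin{itemize}
\item $x_0=z_0$,
\item $x_1, \ldots, x_{p+1}$ lie within distance $1/4$ of $z_1$, and
\item the remaining $p-2$ points lie within distance $1/4$ of $z_2$.
\end{itemize}
Let $U_i$ be the open unit ball about $x_i$, and let $K_i \subset \partial D^*Q$ be the outward unit conormal of $\partial U_i$. The $K_i$ are the images of the cotangent spheres $S^*_{x_i}\R^3$ under the time $1$ geodesic flow, so they are pairwise disjoint.

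Grade the spheres $S^*_x\R^3$ continuously in $x$, and transport these gradings to the $K_i$ by the flow. Join the $K_i$ in a chain by $2p-1$ ambient $0$-surgeries along generic isotropic arcs in the cosphere bundle of $\mathrm{int}\, Q$, framed so that the gradings extend. The result is a graded Legendrian sphere $K \subset \partial D^*Q$.
\end{construction}

The grading orients $K$, and it induces the same orientation on all of the round spheres $\partial U_i$. After an overall choice of sign, we therefore have
\begin{equation} \label{eq:classK}
[K] = e_0 + (p+1)e_1 \in H_2(D^*Q).
\end{equation}

\begin{construction} \label{cons:E} ({\it The sphere $E$})
Let $N$ be the complement of $\Lambda \cup A_0 \cup A_1 \cup K$ in $\partial D^*Q$. Choose a class in $H_2(N)$ whose image in $H_2(D^*Q)$ is $e_1$; this choice will be refined in Lemma \ref{lem:linking}. Let $E$ be a Legendrian sphere that represents the class and is loose in $N$.
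\end{construction}

Such a sphere exists. [The manifold $N$ is simply connected, so the class is spherical. Since $c_1=0$, Gromov's $h$-principle represents it by a Legendrian immersion, which is generically an embedding. A stabilization then makes it loose.] Define
\[
Z = D^*Q \cup H_K \cup H_E.
\]
The spheres $\Lambda$, $A_0$, and $A_1$ persist as Legendrians in $\partial Z$.

\begin{lemma} \label{lem:ball}
The Weinstein domain $Z$ is the standard ball.
\end{lemma}

\begin{proof}
By (\ref{eq:classK}), the classes of $K$ and $E$ form a basis of $H_2(D^*Q)$. Thus $Z$ is simply connected and acyclic. Its handles have index at most $3$, so $\partial Z$ is simply connected as well, and the $h$-cobordism theorem shows that $Z$ is diffeomorphic to a ball.

Let $\gamma \subset Q$ be the segment of the negative first coordinate axis that joins $A_0$ to $\Lambda$. It is the cocore of a $2$-handle of $Q$. It crosses $\partial U_0$ once, transversally, and it misses the other $\partial U_i$. The surgery arcs miss the $3$-dimensional belt sphere $\partial(D^*Q|_\gamma)$ by genericity, and so do the thin tubes around them. Hence $K$ meets this belt sphere transversally in one point, and $K$ is loose in $\partial D^*Q$ by Proposition \ref{prop:flex} (2).

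The sphere $E$ is loose in the complement of $K$, so $Z$ is flexible. Now apply Proposition \ref{prop:flex} (3).
\end{proof}

\begin{remark} \label{rem:dictionary}
The following dictionary with \cite{RS} motivates the construction, but is not used in the proofs. In $\partial D^*D$, each $K_i$ is a meridian of the unknot $\Lambda$, and the clasp between them carries a contractible chord $c_i$ of degree $0$. Passing from $D^*D$ to $D^*Q$ deletes the cotangent fibers at $z_0$ and $z_1$. These represent the cone of $c_0$ and the cone of the row $(c_1 \, \cdots \, c_{p+1})$. The first deletion inverts $c_0$, as Lagrangian surgery at that chord does, and the second inverts the row. The chords belonging to the points near $z_2$ are left alone. They are present only so that the total number of clasps is divisible by $p$, which is needed in the next lemma.
\end{remark}

\subsection{Linking numbers}

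\begin{lemma} \label{lem:linking}
The class of $E$ in $H_2(N)$ can be chosen so that $\Lambda$ has linking number $0$ with both $A_0$ and $A_1$ in $\partial Z \cong S^5$.
\end{lemma}

\begin{proof}
Consider the auxiliary domain
\[
\widehat{Z} = Z \cup H_\Lambda \cup H_{A_0} \cup H_{A_1} = D^*S^3 \cup H_K \cup H_E.
\]
It is obtained from $D^*Q$ by attaching five $3$-handles, so $H_3(\widehat{Z})$ consists of those integer combinations of the five handles whose attaching classes sum to $0$ in $H_2(Q)$. Let $\phi$, $\kappa$, and $\epsilon$ denote the coefficients of $H_\Lambda$, $H_K$, and $H_E$. These can be prescribed freely and determine the other two coefficients, so they are coordinates on $H_3(\widehat{Z}) \cong \Z^3$. The intersection form is skew-symmetric, and we write it as
\[
\omega = a \, \phi \wedge \kappa + b \, \epsilon \wedge \phi + c \, \epsilon \wedge \kappa.
\]

The zero section of $D^*S^3$ has coordinates $(1,0,0)$. Therefore, up to sign, $a$ is the intersection number of the zero section with a chain in $D^*S^3$ bounded by $K$. In $S^*S^3$, the sphere $K$ is homologous to $2p$ coherently oriented cotangent spheres, so $a = \pm 2p$.

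Adding a meridian of $\Lambda$ or of $K$ to the class of $E$ in $H_2(N)$ does not change its image in $H_2(D^*Q)$. It adds a meridian disk to the cycles that run over $H_E$, and so it changes $\omega$ by $\pm \epsilon \wedge \phi$ or $\pm \epsilon \wedge \kappa$, respectively. We can thus arrange that $b=c=-a/p$.

The class $\sigma = H_K - pH_E - H_\Lambda$ generates $H_3(Z \cup H_\Lambda)$, and we compute
\[
\omega(\sigma, \cdot) = -(a+pb)\phi - (a+pc)\kappa + (b-c)\epsilon = 0.
\]
On the other hand, $Z$ is a ball. So, up to sign, the intersection number of $\sigma$ with the generator of $H_3(Z \cup H_{A_j})$ is the linking number of $\Lambda$ with $A_j$.
\end{proof}

\begin{definition}
Fix $E$ as in Lemma \ref{lem:linking}, and fix a contactomorphism $\partial Z \cong S^5$. The Legendrian sphere $\Lambda_p \subset S^5$ is the image of $\Lambda$. We set $W_p = \mathcal{D}(Z,\Lambda)$.
\end{definition}

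\subsection{The branched double cover}

By Proposition \ref{prop:cover} (2), we have $\partial W_p = Y_p$. View $D$ as a hemisphere of $S^3$ by stereographic projection, and use primes to denote mirror images in the other hemisphere. The manifold $M = Q \cup_\Lambda Q'$ is $S^3$ with four balls removed, and
\begin{equation} \label{eq:W}
W_p = D^*M \cup H_K \cup H_{K'} \cup H_E \cup H_{E'}.
\end{equation}
We continue to write $\kappa$ and $\epsilon$ for the cohomology classes dual to the cocores of $H_K$ and $H_E$.

\begin{proof}[Proof of (F1)]
Since $Z$ is contractible, $W_p$ is homotopy equivalent to the suspension of $\Lambda$. Consider the exact sequence
\[
H^3(W_p,Y_p) \rightarrow H^3(W_p) \rightarrow H^3(Y_p) \rightarrow H^4(W_p,Y_p).
\]
The first map is given by the intersection form, which vanishes because it is skew-symmetric on a group of rank one. The last group is $H_2(W_p)=0$. Hence the middle map is an isomorphism.
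\end{proof}

The group $H_2(M)$ is generated by $e_0,e_1,e_0',e_1'$, with the single relation $e_0+e_1=e_0'+e_1'$. It follows from (\ref{eq:classK}) and (\ref{eq:W}) that $H_3(W_p)$ is generated by $H_K - pH_E - H_{K'} + pH_{E'}$. Evaluating on this class, we find that
\begin{equation} \label{eq:kappa}
\kappa \mbox{ generates } H^3(W_p), \quad \quad \epsilon = -p\,\kappa \mbox{ in } H^3(W_p).
\end{equation}

\section{Proof of (F2) via an ADC enlargement} \label{sec:F2}

We undo the inversions by filling in the four missing balls of $M$. Set
\begin{equation} \label{eq:X}
\begin{aligned}
X &= W_p \cup H_{A_0} \cup H_{A_1} \cup H_{A_0'} \cup H_{A_1'} \\
&= D^*S^3 \cup H_K \cup H_{K'} \cup H_E \cup H_{E'}.
\end{aligned}
\end{equation}
We first show that $\partial X$ is ADC. We then apply Theorem \ref{thm:Zhou} to $\partial X$ and restrict the outcome to $Y_p$.

\subsection{Reeb orbits of the enlarged domain}

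The following criterion is of a standard type, cf. \cite{L1, Z2}.

\begin{lemma} \label{lem:ADC}
Let $\mathcal{L} \subset \R^5$ be a graded link of Legendrian spheres with non-degenerate Reeb chords. Suppose that every chord has non-negative degree, and that every cyclically composable word of chords has positive degree. Then surgery on $\mathcal{L} \subset S^5$ produces an ADC contact manifold.
\end{lemma}

\begin{proof}
Realize $S^5$ as an ellipsoid in $\C^3$ with rationally independent frequencies. Its Reeb orbits are non-degenerate and have positive index. Choose a strict Darboux chart centered at a point that is not on a closed orbit. Let $\mathcal{L}_r$ be the image in this chart of $\mathcal{L}$ under the scaling $(x,y,z) \mapsto (rx,ry,r^2z)$. A Reeb chord of $\mathcal{L}_r$ either corresponds to a chord of $\mathcal{L}$ or leaves the chart, and the minimal length of a chord of the second kind tends to $\infty$ as $r \rightarrow 0$.

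There are constants $C_1,C_2>0$, independent of small $r$, such that a chord of length $t$ has degree at least $C_1t-C_2$. [The Reeb flow is unitary, and it rotates the determinant at a constant positive speed. The grading is a real lift of the phase of the Lagrangian cone over $\mathcal{L}_r$. This lift is bounded independently of $r$, because the scaling preserves the tangent planes of the Lagrangian projection. The degree of a chord differs by a bounded amount from the total change of phase, suitably normalized.]

Thus, for small $r$, all chords of the second kind have positive degree. Fix such an $r$ and make a small generic perturbation of $\mathcal{L}_r$. Every cyclically composable word of chords, of any action, now has positive degree.

Apply Proposition \ref{prop:orbits} (1) with $T=1,2,\ldots$, using a nested sequence of thinner and thinner handles. The resulting domains are nested. When their boundaries are identified by the Liouville flow, the contact forms therefore form a non-increasing sequence, as required.
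\end{proof}

\begin{proposition} \label{prop:XADC}
The contact manifold $\partial X$ is ADC.
\end{proposition}

\begin{proof}
The loose charts of $E$ and $E'$ are disjoint from all of the other attaching spheres. By Proposition \ref{prop:orbits} (2), it suffices to treat the boundary of
\[
X_0 = D^*S^3 \cup H_K \cup H_{K'}.
\]

\medskip

\noindent{\bf Step 1.} Present $X_0$ by a link in $\R^5$.

\medskip

Now that the missing balls have been filled in, we can shrink the radii of all the $U_i$ and $U_i'$ to $0$ simultaneously. This is a Legendrian isotopy in $S^*S^3$ from the $K_i$ and $K_i'$ to $4p$ distinct cotangent spheres. Extend it to a contact isotopy, and let it carry along the framed surgery arcs.

Next, remove from $S^3$ a small ball that misses the projections of these spheres and arcs. This presents $D^*S^3$ as the standard ball $D^*D^3$ with one handle attached along the Legendrian unknot $O = \partial D^3$. A cotangent sphere at a point near $\partial D^3$ is a small meridian of $O$, that is, the boundary of a linking disk. After a further contact isotopy, $X_0$ is therefore obtained from the standard ball by attaching handles along a link $O \cup K \cup K' \subset \R^5$ of the following form:
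\begin{itemize}
\item $O$ is the standard unknot, with one Reeb chord, and
\item each of $K$ and $K'$ is obtained from $2p$ small meridians of $O$ by ambient $0$-surgeries along generic arcs.
\end{itemize}

\medskip

\noindent{\bf Step 2.} Compute the degrees of the Reeb chords.

\medskip

Near a meridian, we can take $O$ to be a horizontal sheet of the front. The meridian can be drawn as a saucer with two convex sheets whose lower sheet dips through $O$. It has one chord to itself, of degree $2$, and there are two chords between it and $O$. Suppose that $O$ and the lower sheet have the same Maslov potential. Then the chord from $O$ to the upper sheet is a minimum of the height difference and has degree $0$, while the chord from the lower sheet to $O$ is a maximum and has degree $1$.

The gradings in Construction \ref{cons:K} vary continuously with the base point of the cotangent sphere, and they extend over the tubes. Hence all of the meridians that make up $K$ have the same grading relative to $O$, and the same is true for $K'$. After shifting the potentials of $K$ and $K'$, the degrees just computed hold at every meridian. By Proposition \ref{prop:surgery} (3), the complete list of chords is:

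\medskip

\begin{center}
\begin{tabular}{l|c}
Reeb chord & Degree \\
\hline
from $O$ to itself, or from a meridian to itself & $2$ \\
on a surgery tube & $1$ \\
from $K$ or $K'$ to $O$ & $1$ \\
from $O$ to $K$ or $K'$ & $0$
\end{tabular}
\end{center}

\medskip

A cyclically composable word cannot consist only of chords from the last row, since it would never return to $O$. So Lemma \ref{lem:ADC} applies.
\end{proof}

\subsection{Restricting to the branched cover}

Let $P = X \setminus \mathrm{int}\, W_p$. This is a Weinstein cobordism from $Y_p$ to $\partial X$ made of four $3$-handles.

\begin{lemma} \label{lem:restrict}
A class in $H^3(P)$ that vanishes on $\partial X$ also vanishes on $Y_p$.
\end{lemma}

\begin{proof}
Such a class comes from $H^3(P,\partial X) \cong H_3(P,Y_p)$. Under Poincar\'e duality, restriction to $Y_p$ becomes the boundary map $H_3(P,Y_p) \rightarrow H_2(Y_p)$, whose image is spanned by $A_0,A_1,A_0',A_1'$. By Lemma \ref{lem:linking}, each $A_j$ is null-homologous in the complement of a neighborhood of $\Lambda$ in $\partial Z$. This complement is a subset of $Y_p$, so $[A_j]=0$ in $H_2(Y_p)$. The same applies to $A_j'$.
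\end{proof}

\begin{proof}[Proof of (F2)]
Let $W$ be a Liouville filling of $Y_p$ with $H^2(W)=0$. After rescaling and inserting a piece of the symplectization, we can form the Liouville domain $\widetilde{X} = W \cup P$.

The manifold $\partial X$ is simply connected. Since attaching $3$-handles cannot enlarge $H^2$, we have $H^2(X)=H^2(\widetilde{X})=0$. Thus $X$ and $\widetilde{X}$ are both topologically simple fillings of $\partial X$.

In (\ref{eq:X}), the handle $H_E$ can be attached last, along a loose sphere. By Proposition \ref{prop:OC} (3), the class $\epsilon \in H^3(X)$ dual to its cocore satisfies $\acc(\epsilon)=0$. By (\ref{eq:LES}), $\epsilon$ lies in the image of $\delta$. Proposition \ref{prop:XADC} and Theorem \ref{thm:Zhou} now provide a class $\widetilde{\epsilon} \in H^3(\widetilde{X})$ in the image of $\delta$ with
\[
\widetilde{\epsilon}\,|_{\partial X} = \epsilon|_{\partial X}.
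\]

Set $u = \widetilde{\epsilon}\,|_W$. We have $\acc(\widetilde{\epsilon})=0$, so the transfer map gives $\acc(u)=0$. Applying Lemma \ref{lem:restrict} to $\widetilde{\epsilon}\,|_P - \epsilon|_P$ and then using (\ref{eq:kappa}), we obtain
\[
u|_{Y_p} = \epsilon|_{Y_p} = -p\,\kappa|_{Y_p}.
\]
By (F1), $-\kappa|_{Y_p}$ is a generator of $H^3(Y_p)$.
\end{proof}

\section{Proof of (F3) via the Leavitt algebra} \label{sec:F3}

In this section all coefficients are in $\F_p$. We pass to a subdomain $V \subset W_p$ in which the surgery tubes no longer appear, and we construct a functor from $\W(V)$ to the category $\Perf(L)$ of perfect complexes of right $L$-modules.

\subsection{A subdomain of $W_p$}

In (\ref{eq:W}), insert a long piece of the symplectization between $D^*M$ and the handles. Place in it the Lagrangian cobordism from $\bigsqcup_i K_i$ to $K$ given by Proposition \ref{prop:surgery} (2). Together with the core of $H_K$, this cobordism forms a connected Lagrangian $R$, diffeomorphic to $S^3$ with $2p$ balls removed. Let $R'$ be its mirror image, which is disjoint from $R$.

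A neighborhood of $D^*M \cup R \cup R'$ is the Weinstein domain
\[
V = D^*M \cup D^*R \cup D^*R',
\]
where the generalized handles are attached along $\mathcal{K} = \bigsqcup_i (K_i \sqcup K_i')$. The embedding $V \subset W_p$ is exact, because the Liouville form has a primitive on $R \cup R'$ that vanishes near the whole boundary. A cotangent fiber $C$ of $R$ is a cocore of $V$, and
\begin{equation} \label{eq:kappaV}
\kappa|_V = \pm [C].
\end{equation}

We grade $V$ by restricting the trivialization of the canonical bundle of $W_p$. By Construction \ref{cons:K}, $R$ is then a graded Lagrangian that induces the chosen grading on every $K_i$. The corresponding statement holds for $R'$.

\subsection{A functor to Leavitt modules}

\begin{proposition} \label{prop:functor}
There is a functor $\W(V) \rightarrow \Perf(L)$ that sends $C$ to a shift of the free module $L$.
\end{proposition}

\begin{proof}
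We define the functor on each piece of $V$, and then glue.

\medskip

\noindent{\bf Step 1.} The piece $D^*M$.

\medskip

Define $c_0, \ldots, c_{2p-1} \in L$ by
\[
c_0=1, \quad \quad c_i = s_i \,\mbox{ for } 1 \leq i \leq p+1, \quad \quad c_i = 0 \,\mbox{ for } i>p+1.
\]
For an open set $U \subset S^3$, let $L_U$ denote the constant sheaf on $U$ with stalk $L$, extended by zero. Consider the two term complex of sheaves of right $L$-modules
\[
\mathcal{F} = \left[ \, \bigoplus_{i=0}^{2p-1} \big(L_{U_i} \oplus L_{U_i'}\big) \longrightarrow L_{S^3} \right],
\]
in which the map on $L_{U_i}$ and on $L_{U_i'}$ is left multiplication by $c_i$. Restrict $\mathcal{F}$ to $\mathrm{int}\, M$. It has the following properties.
\begin{itemize}
\item[(i)] Its singular support at infinity lies in $\mathcal{K}$, since that of $L_{U_i}$ is the outward conormal $K_i$.
\item[(ii)] Its stalks are perfect. Along $K_i$ its microstalk comes only from the summand $L_{U_i}$, and is a shift of $L$. The same holds along $K_i'$.
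\item[(iii)] Its stalks near $\partial M$ are acyclic. Indeed, near $A_0$ and $A_0'$ the stalk is the identity map $L \rightarrow L$, while near $A_1$ and $A_1'$ it is the isomorphism $(s_1 \, \cdots \, s_{p+1}): L^{p+1} \rightarrow L$.
\end{itemize}
By (i), (ii), and Proposition \ref{prop:GPS} (1), taking morphisms into $\mathcal{F}$ defines a functor from $\W(D^*M,\partial M \cup \mathcal{K})$ to $\Perf(L)$. By (iii) and Proposition \ref{prop:GPS} (2), it descends to a functor
\[
\Phi_1: \W(D^*M,\mathcal{K}) \rightarrow \Perf(L).
\]

Grade the linking disk of $K_i$ using the grading of $K_i$. Then $\Phi_1$ sends this disk to $L[d]$ for some $d \in \Z$. The integer $d$ does not depend on $i$, because the pairs $(U_i,K_i)$, together with their gradings, are translates of one another. In the same way, all of the linking disks of the $K_i'$ are sent to $L[d']$ for a single $d'$.

\medskip

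\noindent{\bf Step 2.} The pieces $D^*R$ and $D^*R'$.

\medskip

Constant local systems on $R$ and $R'$, with stalks suitable shifts of $L$, define a functor
\[
\Phi_2: \W\big(D^*(R \sqcup R'), \mathcal{K}\big) \rightarrow \Perf(L).
\]
The gradings of the $K_i$ extend over $R$, and those of the $K_i'$ extend over $R'$. We can therefore choose the two shifts so that $\Phi_2$ sends the linking disk of every $K_i$ to $L[d]$ and that of every $K_i'$ to $L[d']$.

\medskip

\noindent{\bf Step 3.} Gluing.

\medskip

Each component of $\mathcal{K}$ is a $2$-sphere. The category $\W(T^*S^2)$ is generated by a cotangent fiber, whose endomorphism algebra $C_{-*}(\Omega S^2)$ is the free algebra on one closed generator of degree $-1$. Up to equivalence, a functor $\W(T^*S^2) \rightarrow \Perf(L)$ is thus determined by an object and the class of an endomorphism of degree $-1$.

The derived endomorphism algebra of a shift of $L$ is concentrated in degree $0$, so for such an object this class is zero. It follows that $\Phi_1$ and $\Phi_2$ have equivalent restrictions to $\W(T^*\mathcal{K})$. Proposition \ref{prop:GPS} (3) produces a functor on $\W(V)$ that extends both, and it sends $C$ to the stalk of the local system on $R$.
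\end{proof}

\begin{proof}[Proof of (F3)]
The functor from Proposition \ref{prop:functor} and the trace from Proposition \ref{prop:trace} give linear maps
\[
HH_0(\W(V)) \longrightarrow HH_0(\Perf(L)) = L/[L,L] \stackrel{\tr}{\longrightarrow} \F_p.
\]
Their composition sends the class of $\mathrm{id}_C$ to $\pm\tr(1) = \pm 1$, so this class is non-zero. By Proposition \ref{prop:OC} (1) and (2), we have $\acc([C]) \neq 0$ in $SH^3(V;\F_p)$.

By (\ref{eq:kappaV}), the transfer map carries $\acc(\kappa)$ to $\pm\acc([C])$. Hence $\acc(\kappa) \neq 0$ in $SH^3(W_p;\F_p)$. Since $\kappa$ spans $H^3(W_p;\F_p)$ by (\ref{eq:kappa}), this proves (F3) and completes the proof of Theorem \ref{thm:fillings}.
\end{proof}

\section{Proof of the remaining theorems} \label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:cobordism}]
By Proposition \ref{prop:flex} (1), $\Lambda_p$ is formally Legendrian isotopic to the unknot. The almost symplectic type of a double depends only on the formal class of the attaching sphere. By Lemma \ref{lem:ball}, $W_p$ is therefore almost symplectomorphic to $\mathcal{D}(D^*D^3,\partial D^3) = D^*S^3$.

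Suppose that $G$ is a Liouville cobordism with negative end $Y_p$ and positive end $Y_q$, and that $G$ is a homology product. Then $W = W_p \cup G$ is a Liouville filling of $Y_q$, and excision gives $H^2(W) \cong H^2(W_p)=0$. Apply (F2) for the prime $q$ to obtain $u \in H^3(W)$ such that $\acc(u)=0$ and $u|_{Y_q}$ is $q$ times a generator.

Because $G$ is a homology product, $u|_{Y_p}$ is also $q$ times a generator. By (F1), the same is true of $u|_{W_p}$. The transfer map shows that $\acc(u|_{W_p})=0$. After reducing mod $p$, (F3) forces $q \equiv 0 \pmod p$, and so $q=p$.

A contactomorphism from $Y_p$ to $Y_q$ would provide such a $G$ as a region in the symplectization, and the last statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statement (1) follows from Propositions \ref{prop:flex} (1) and \ref{prop:cover} (1). For (2), suppose that a contactomorphism of $S^5$ carries $B(\Lambda_p)$ to $B(\Lambda_q)$. Then $Y_p$ and $Y_q$ are contactomorphic by Proposition \ref{prop:cover} (2), and Theorem \ref{thm:cobordism} gives $p=q$.

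Finally, an isotopy of closed contact submanifolds extends to an ambient contact isotopy. Thus the $B(\Lambda_p)$ are pairwise not contact isotopic.
\end{proof}

\end{document}
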